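\documentclass{amsart}
\usepackage{enumerate,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\Oo{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\TT{{\mathcal T}}
\def\e{\varepsilon}
\newcommand{\df}[1]{\textbf{#1}}

\title[Optimal Tails for Matchings of Coin-Flips]{Optimal Tails for Translation-Equivariant Matchings of Coin-Flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Flip a fair coin at every site of $\Z^d$, match heads to tails by a deterministic rule that commutes with translations, and let $Z$ be the length of the edge at the origin. We find the optimal tail of $Z$ for every $d\geq2$. For $d=2$ it is of order $1/(r\sqrt{\log r})$, which is smaller than the known bound $C/r$. For $d\geq3$ it is $(4+o(1))2^{-(2r+1)^d}$ in the $l^\infty$ norm; this is asymptotically twice the probability that all the coins within distance $r$ of the origin agree.
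\end{abstract}
\maketitle

\section{Introduction}
Let $\gamma\in\{0,1\}^{\Z^d}$ be distributed according to the product measure $\P$ with parameter $\frac12$. The \df{sign} of a site $x\in\Z^d$ is $\xi(x):=2\gamma(x)-1$. Sites of sign $1$ form the set $\HH$ of \df{heads}, and the others form the set $\TT$ of \df{tails}. Put $\theta^z\gamma(x):=\gamma(x-z)$. An object is \df{equivariant} if it is a measurable function of $\gamma$ and, almost surely, replacing $\gamma$ by $\theta^z\gamma$ translates it by $z$. A \df{translation-equivariant matching rule}, or simply a \df{rule}, is an equivariant involution $\Phi$ of $\Z^d$ that exchanges heads and tails.

We write $\|\cdot\|$ for the $l^\infty$ norm, $\Oo$ for the origin, $e_1,\dots,e_d$ for the standard basis, and $B(x,r):=\{y\in\Z^d:\|y-x\|\leq r\}$. Positive constants $c,C$ depend only on $d$, unless we say otherwise, and may change from line to line. Holroyd and Peres \cite{HP} asked how light the tail of $Z=Z_\Phi:=\|\Phi(\Oo)\|$ can be. We answer this up to a constant factor when $d=2$, and up to a factor $1+o(1)$ when $d\geq3$.

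\begin{theorem}\label{plane}
Let $d=2$. There exists a rule such that for all $r\geq2$,
\begin{equation}\label{planeupper}
\P(Z>r)\leq\frac{C}{r\sqrt{\log r}}.
\end{equation}
Conversely, every rule satisfies, for all $r\geq2$,
\begin{equation}\label{planelower}
\int_0^r\P(Z>t)\,dt\geq c\sqrt{\log r}.
\end{equation}
In particular, the constant $C$ in \eqref{planeupper} cannot be replaced by $o(1)$.
\end{theorem}

\begin{corollary}\label{test}
Let $d=2$, and let $\psi$ be concave and non-decreasing on $[0,\infty)$ with $\psi(0)=0$. There exists a rule with $\E\psi(Z)<\infty$ if and only if
\[\int_2^\infty\frac{\psi(r)}{r^2\sqrt{\log r}}\,dr<\infty.\]
A single rule works for all such $\psi$.
\end{corollary}

For an integer $r\geq1$ we always write
\[m:=2r+1\qquad\text{and}\qquad q_r:=2^{-m^d-m^{d-1}}.\]

\begin{theorem}\label{space}
Let $d\geq3$. There exists a rule such that for all integers $r\geq1$,
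\begin{equation}\label{spaceupper}
\P(Z>r)\leq4\cdot2^{-m^d}+m^Cq_r.
\end{equation}
Conversely, every rule satisfies, for all integers $r\geq1$,
\begin{equation}\label{spacelower}
\P(Z>r)+\P(Z\geq2r)\geq4\cdot2^{-m^d}+q_r.
\end{equation}
\end{theorem}

If a rule has $\P(Z>r)=O(2^{-m^d})$, then $\P(Z\geq2r)=o(q_r)$. Thus the rule in \eqref{spaceupper} satisfies
\[\P(Z>r)=(4+o(1))\,2^{-(2r+1)^d},\]
no rule has $\limsup 2^{m^d}\P(Z>r)<4$, and even the second term of \eqref{spaceupper} is optimal up to a polynomial factor. The proofs of \eqref{planelower} and \eqref{spacelower} also apply to invariant matchings that use extra randomness.

We now describe the earlier results. A construction of Meshalkin \cite{Mesh} gives the tail $Cr^{-1/2}$ in every dimension, and for $d=1,2$ every rule has $\E Z^{d/2}=\infty$ \cite{HP}. The first improvement for $d\geq2$ is due to Soo.

\begin{theorem}[\cite{Soo}]
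For every $d\geq1$, some rule has $\P(Z>r)\leq C(\log r)^4r^{-2d/(d+4)}$ for all $r\geq2$.
\end{theorem}

This was strengthened by Tim\'ar.

\begin{theorem}[\cite{T09}]
For $d=2$, some rule has $\P(Z>r)\leq C/r$. For $d\geq3$ and $\e>0$, some rule has $\P(Z>r)\leq C_\e\exp(-c_\e r^{d-2-\e})$.
\end{theorem}

For two independent Poisson processes, Holroyd, Pemantle, Peres and Schramm \cite{HPPS} used extra randomness to obtain the tails $C/r$ for $d=2$ and $C\exp(-cr^d)$ for $d\geq3$. Tim\'ar \cite{T23} obtained the latter bound without extra randomness, by combining the allocation of \cite{MT} with a theorem of Bowen, Kun and Sabok \cite{BKS}. Related results for perturbed lattices and non-amenable graphs are in \cite{ESY,SY}. These exponential bounds all leave the constant in the exponent undetermined. For transports from Lebesgue measure to a planar Poisson process, Huesmann and Sturm \cite{HS} proved that $\int^\infty\psi(r)r^{-2}\,dr<\infty$ suffices for a concave cost $\psi$ to have finite mean. The tail $C/r$ gives the same condition. For $\psi(r)\sim r/(\log r)^a$ it reads $a>1$, whereas by Corollary \ref{test} the exact condition for coin-flips is $a>\frac12$.

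The bound \eqref{planelower} is essentially the lower bound of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}; see also \cite{HMO} for its use with stationary matchings. We include a proof for completeness. The new part of Theorem \ref{plane} is \eqref{planeupper}.

\paragraph{Outline of the Proof}
In both cases we construct a fractional matching and round it using \cite{BKS}, as in \cite{T23}.

In the plane we even out the density of heads over larger and larger squares. Passing from side $R$ to side $R^2$ requires a flux of order $\sqrt{\log R}$, as in \cite{AKT}. We divide this flux equally among the dyadic step lengths $s$ between $\sqrt R$ and $R$. The fraction of the mass that takes a step of length $s$ is then of order $1/(s\sqrt{\log s})$.

For $d\geq3$, the Brunn--Minkowski inequality shows that the likeliest local obstruction to a matching with edges of length at most $r$ is a single site that sees almost no coins of the other sign. We match such sites first. The remaining sites receive a slowly varying random radius, and we verify Hall's condition for the resulting graph. Graphs defined by random radii appear in \cite{SY}, and Hall's theorem is combined with a Lipschitz regularization of the radius in \cite{ESY}. To avoid any loss in the radius, we treat small sets exactly, and control large sets with a field whose divergence is $\xi$. Such fields are used for related purposes in \cite{ST,CPPR}.

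\paragraph{Outline of Paper}
Section \ref{secfrac} concerns rounding. Theorem \ref{plane} and Corollary \ref{test} are proved in Section \ref{secplane}. Section \ref{secdefects} contains the probability estimates for $d\geq3$, and Section \ref{secspace} deduces Theorem \ref{space}. Some open problems are listed at the end.

\section{Fractional Matchings}\label{secfrac}
We will often use the \df{mass transport principle}: if $T(x,y)\geq0$ is random and its law is invariant under simultaneous translation of $x$ and $y$, then $\E\sum_yT(\Oo,y)=\E\sum_yT(y,\Oo)$. This holds because $\E T(\Oo,y)=\E T(-y,\Oo)$.

A \df{fractional perfect matching} of a graph is a non-negative function on its edges whose sum at every vertex is $1$. An infinite, connected, locally finite graph is \df{one-ended} if deleting finitely many vertices always leaves exactly one infinite component.

\begin{theorem}[{\cite[Theorem 1.1]{BKS}}]\label{bks}
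Let $G$ be an equivariant graph whose vertices are sites and whose edges join heads to tails. Suppose that $G$ is almost surely locally finite, connected and one-ended, and that it has an equivariant fractional perfect matching which is positive on every edge. Then $G$ has an equivariant perfect matching.
\end{theorem}

The theorem is stated in \cite{BKS} for hyperfinite one-ended bipartite graphings. To obtain the form above, take the configurations $\gamma$ for which $\Oo$ is a vertex, and join $\gamma$ to $\theta^{-y}\gamma$ when $\{\Oo,y\}$ is an edge. The components of this graphing are copies of $G$, since the action is almost surely free. It is hyperfinite since $\Z^d$ is amenable.

A \df{fractional rule} is an equivariant fractional perfect matching $\tau$ of the complete bipartite graph between $\HH$ and $\TT$. We regard $\tau$ as a symmetric function on pairs of sites, and set $\overline\tau(r):=\E\sum_{\|y\|>r}\tau(\Oo,y)$. Theorem \ref{bks} keeps track only of the support of $\tau$, so we need to thin the support before applying it. Extreme points are used in a similar way in \cite{BKS}.

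\begin{proposition}[Rounding]\label{round}
Let $d=2$. For every fractional rule $\tau$ there exists a rule such that $\P(Z>2r)\leq4\overline\tau(r)+4\cdot2^{-r}$ for all integers $r\geq1$.
\end{proposition}

\begin{proof}
Consider the convex set of fractional rules $\sigma$ with $\E\sigma(\Oo,y)=\E\tau(\Oo,y)$ for all $y$. Give each coordinate $\sigma(\Oo,y)$ the weak topology of $L^2(\P)$. Since the expectations are fixed, the condition $\sum_y\sigma(\Oo,y)=1$ is equivalent to the closed condition that all finite subsums are at most $1$. Hence the set is compact, and it has an extreme point $\sigma$.

The graph $\{\sigma>0\}$ almost surely has no cycle. Otherwise there are a deterministic cycle $L$, a number $\delta>0$, and an event $A$ of positive probability on which $\sigma\geq\delta$ along $L$. As the action is free, we may shrink $A$ so that $A\cap\theta^zA=\emptyset$ for $0<\|z\|\leq\operatorname{diam}L$. Split $A$ into two events $A_+,A_-$ of equal probability. Put the values $\delta,-\delta$ alternately along $z+L$ when $\theta^{-z}\gamma\in A_+$, and the opposite values when $\theta^{-z}\gamma\in A_-$. Adding this function to $\sigma$, or subtracting it, keeps us in the convex set. This contradicts extremality.

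Thus $\{0<\sigma<1\}$ is a forest in which all degrees are at least $2$. Inside any box it has no more edges than vertices. Counting edges of length at most $l$, and letting first the box and then $l$ grow, we see that its expected degree at $\Oo$ is at most twice the probability that $\Oo$ is a vertex. So all degrees equal $2$, and the weights along each component alternate between two values with sum $1$. Round the values of $\sigma$ above $\frac12$ to $1$, and those below $\frac12$ to $0$. This gives a fractional rule $\sigma'$ with at most two edges at each site, and $\mathbf 1_{[\sigma'>0]}\leq2\sigma$.

For a head $h$, let $N(h)$ consist of $h$ and the nearest head in each of the four axis directions. The relation $h'\in N(h)$ is symmetric, so
\[\tau'(h,t):=\frac15\sum_{h'\in N(h)}\sigma'(h',t)\]
is a fractional rule. Its support $G$ is locally finite. Consecutive heads of a row or column have a common neighbour in $G$, and deleting finitely many vertices destroys only finitely many of these connections. Almost surely, for any two rows there are infinitely many columns that meet both in heads, and vice versa. Hence after the deletion all heads outside a large box remain connected, and all but finitely many tails are adjacent to one of them. If nothing is deleted, the argument connects all sites. So $G$ is connected and one-ended, and Theorem \ref{bks} gives a rule contained in $G$.

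If a tail $t$ is matched to a head $h$ with $\|h-t\|>2r$, then either $t$ has a $\sigma'$-edge longer than $r$, or $N(h)\not\subset B(h,r)$. By mass transport,
\[\P(Z>2r)=2\P(\Oo\in\TT,\ Z>2r)\leq2\big(2\overline\tau(r)+\tfrac12\cdot4\cdot2^{-r}\big).\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{plane}}\label{secplane}
\subsection{Sharing the Flux}
In this section $d=2$. Independently of $\gamma$, choose nested partitions of $\Z^2$ into grids of squares of side $2^k$, $k\geq0$, each grid being uniformly shifted. This extra randomness will be averaged out. Put $R_n:=2^{2^n}$. Let $\mu_0:=1+\xi$, and for $n\geq1$ let $\mu_n(x)$ be the average of $\mu_0$ over the $R_n$-square containing $x$. A \df{plan} from $\mu$ to $\nu$ is a function $\pi\geq0$ with $\sum_y\pi(x,y)=\mu(x)$ and $\sum_x\pi(x,y)=\nu(y)$. All our plans will commute with simultaneous translation of $\gamma$ and the grids.

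\begin{lemma}[One stage]\label{stage}
For each $n\geq1$ there is a plan $\pi_n$ from $\mu_n$ to $\mu_{n+1}$ that moves mass only within $R_{n+1}$-squares and satisfies, for all $r\geq0$,
\[\E\sum_{\|y\|>r}\pi_n(\Oo,y)\leq\frac{C2^{-n/2}}{\max(r,R_{n-1})}.\]
\end{lemma}

\begin{proof}
Condition on the grids. Write $R=R_n$ and fix a square $Q$ of side $R_{n+1}=R^2$. Bisect it repeatedly, alternating between the two coordinates, until the $R$-squares are reached. Suppose that the rectangle $P$ is bisected in coordinate $i(P)$, and let $l_P$ be its side length in that coordinate; then $l_P^2\leq2|P|$. Let $h_P$ equal $1$ on the first half of $P$, $-1$ on the second half, and $0$ elsewhere. These Haar functions are orthogonal, and on $Q$ we have
\[\mu_n-\mu_{n+1}=\sum_Pa_Ph_P,\qquad a_P:=\frac1{|P|}\sum_x\xi(x)h_P(x).\]
The $a_P$ are uncorrelated, with variances $1/|P|$. For each $i$, every site of $Q$ lies in $2^n$ rectangles with $i(P)=i$.

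Let $S$ be the set of powers of $2$ in $(R_{n-1},R_n]$, and let $J:=|S|=2^{n-1}$. For $s\in S$ and $i=i(P)$, put
\[g_{P,s}(x):=\sum_{k\geq0}h_P(x-kse_i).\]
Since $s$ divides $l_P/2$, we have $0\leq g_{P,s}\leq l_P/(2s)$, and $g_{P,s}(x)=0$ unless both $x$ and $x+se_i$ lie in $P$. Also $g_{P,s}(x)-g_{P,s}(x-se_i)=h_P(x)$. Therefore the functions $f_{s,i}:=J^{-1}\sum_{P:\,i(P)=i}a_Pg_{P,s}$ satisfy, for $x\in Q$,
\begin{equation}\label{flux}
\sum_{s\in S}\sum_{i=1}^2\big(f_{s,i}(x)-f_{s,i}(x-se_i)\big)=\mu_n(x)-\mu_{n+1}(x)
\end{equation}
and
\begin{equation}\label{variance}
\E f_{s,i}(x)^2\leq\frac{2^n}{2J^2s^2}=\frac1{Js^2}.
\end{equation}

Call $Q$ \df{successful} if $\mu_n\geq\frac12$ and $|f_{s,i}|\leq1/(8J)$ throughout $Q$, for all $s$ and $i$. In that case send mass $f_{s,i}(x)$ from $x$ to $x+se_i$, where a negative amount is sent in the opposite direction. A site takes part in at most $4J$ transfers, so it sends at most $\frac12$; the rest of its mass stays in place. By \eqref{flux} this is a plan from $\mu_n$ to $\mu_{n+1}$ on $Q$. If $Q$ is not successful, put $\pi_n(x,y):=\mu_n(x)/|Q|$ for $x,y\in Q$.

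By \eqref{variance}, successful squares contribute at most
\[\sum_{s\in S,\ s>r}\frac4{s\sqrt J}\leq\frac8{\sqrt J\max(r,R_{n-1})}\]
to the expectation in the lemma. Each $f_{s,i}(x)$ is a linear combination of independent signs, and $s^2\geq R$. By Hoeffding's inequality, $Q$ is unsuccessful with probability at most
\[R^4\big(e^{-R^2/8}+4Je^{-R/(128J)}\big)\leq CR^{-3}.\]
So unsuccessful squares contribute at most $CR^{-3}\leq C2^{-n/2}R^{-2}$ when $r<R^2$, and nothing when $r\geq R^2$.
\end{proof}

\begin{proof}[Proof of \eqref{planeupper}]
Let $\pi_0$ spread the mass at each site uniformly over its $R_1$-square. Given $\gamma$ and the grids, let $P_x$ be the law of the Markov chain with $X_0=x$ whose step from time $k$ to time $k+1$ has kernel $\pi_k(y,y')/\mu_k(y)$; the chain stays put if $\mu_k(y)=0$. Then $\sum_x\mu_0(x)P_x(X_k=y)=\mu_k(y)$. Define the probability measure $\Q(\cdot):=\E[\mu_0(\Oo)P_\Oo(\cdot)]$. By mass transport,
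\[\Q(\|X_{k+1}-X_k\|>r)=\E\sum_{\|y\|>r}\pi_k(\Oo,y).\]
For $r=0$ these numbers are summable by Lemma \ref{stage}, so the chain is eventually equal to some site $X_\infty$.

Put $\pi^+(x,y):=\mu_0(x)P_x(X_\infty=y)$. Since $\mu_k(y)\to1$ almost surely, Fatou's lemma gives $\sum_x\pi^+(x,y)\leq1$. This sum has mean $1$ by mass transport. Hence $\pi^+$ is a plan from $1+\xi$ to the constant function $1$.

Suppose that $R_n\leq r<R_{n+1}$ with $n\geq2$. The steps with $k\leq n-2$ have total length at most $2R_{n-1}\leq r/2$. So if $\|X_\infty-X_0\|>r$, then either one of the steps $k=n-1,n,n+1$ is longer than $r/6$, or a later step is non-zero. By Lemma \ref{stage},
\[\Q(\|X_\infty\|>r)\leq\frac{C2^{-n/2}}r+\sum_{k\geq n+2}\frac{C2^{-k/2}}{R_{k-1}}\leq\frac C{r\sqrt{\log r}}.\]

Construct a plan $\pi^-$ from $1-\xi$ to $1$ in the same way. For a head $h$ and a tail $t$, let
\[\tau(h,t):=\frac12\,\E\Big(\sum_y\pi^+(h,y)\pi^-(t,y)\ \Big|\ \gamma\Big).\]
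This is a fractional rule. If $\|h-t\|>2r$, then $\|h-y\|>r$ or $\|t-y\|>r$, so mass transport gives $\overline\tau(2r)\leq2\Q(\|X_\infty\|>r)$. Now apply Proposition \ref{round}.
\end{proof}

\noindent Remark: The converse in Theorem \ref{plane} cannot be made pointwise in $r$. Indeed, take $S=\{R_n\}$ and $J=1$ in the proof of Lemma \ref{stage}. Then step $k$ is non-zero with probability at most $C2^{k/2}/R_k$, and is longer than $R_k$ with probability at most $CR_k^{-3}$. The resulting rule has $\P(Z>r)\leq Cr^{-2}\sqrt{\log r}$ along the sequence $r=12R_n$.

\subsection{The Lower Bound}
\begin{proof}[Proof of \eqref{planelower}]
The left side of \eqref{planelower} is $\E\min(Z,r)$, and it suffices to treat $r=4^n$ with $n\geq1$. The triangle $\Delta_*\subset\R^2$ with vertices $(0,0),(r,0),(0,r)$ has level $n$. Divide each triangle of level $k\geq1$ into $16$ congruent triangles of level $k-1$, by lines parallel to its sides. For a triangle $\Delta$ of level $k\geq1$, let $\chi_\Delta$ be the continuous function that vanishes outside $\Delta$, is affine on each of the $16$ pieces, equals $4^{k-1}$ at the interior vertex nearest to the right angle, and vanishes at the other vertices. Then $|\nabla\chi_\Delta|^2\leq2$ and $\int_\Delta\nabla\chi_\Delta=0$. The sum $a_\Delta:=\sum_x\xi(x)\chi_\Delta(x)$ has standard deviation $v_k\geq c16^k$ depending only on $k$. Since $\E a_\Delta^4\leq3v_k^4$, H\"older's inequality gives $\E|a_\Delta|\geq v_k/\sqrt3$.

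Let $\delta:=(32n)^{-1/2}$ and $f_n:=0$. Given $f_k$, which is affine on each triangle of level $k$, call such a triangle \df{active} if $|\nabla f_k|\leq1$ on it, and put
\[f_{k-1}:=f_k+\delta\sum_{\Delta\text{ active}}\operatorname{sgn}(a_\Delta)\chi_\Delta.\]
For every $\gamma$, the gradients of the increments are orthogonal in $L^2(\Delta_*)$. So the average of $|\nabla f_k|^2$ over $\Delta_*$ is at most $2n\delta^2=\frac1{16}$, and at most a fraction $\frac1{16}$ of the triangles of level $k$ are inactive. Applying the Cauchy--Schwarz inequality to the inactive ones, we obtain
\[\E\sum_x\xi(x)f_0(x)\geq\delta\sum_{k=1}^n16^{n-k}v_k\Big(\frac1{\sqrt3}-\frac14\Big)\geq cr^2\sqrt n.\]
On the other hand, $f_0$ vanishes outside $\Delta_*$ and $|\nabla f_0|\leq2$. Hence
\[\sum_x\xi(x)f_0(x)=\sum_{h\in\HH}\big(f_0(h)-f_0(\Phi(h))\big)\leq C\sum_{x\in\Delta_*\cap\Z^2}\min(\|\Phi(x)-x\|,r).\]
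The right side has mean at most $Cr^2\,\E\min(Z,r)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{test}]
Since $Z\geq1$, we may assume that $\psi$ is linear on $[0,1]$. Then $\E\psi(Z)=\int_0^\infty\psi'(t)\P(Z>t)\,dt$. Let $p(t):=1/(t\sqrt{\log t})$ for $t\geq2$, and $p(t):=p(2)$ for $t<2$. The rule in \eqref{planeupper} has $\E\psi(Z)\leq C\int\psi'p$. By \eqref{planelower}, every rule has $\int_0^r\P(Z>t)\,dt\geq c\int_0^rp$ for all $r>0$. As $\psi'$ is non-negative and non-increasing, this gives $\E\psi(Z)\geq c\int\psi'p$. Finally, $\int\psi'p=\int\psi|p'|$, and $|p'(t)|$ is of order $1/(t^2\sqrt{\log t})$ for $t>2$.
\end{proof}

\section{Tight Sets, Fields and Defects}\label{secdefects}
\subsection{Basic Set-Up}
From now on $d\geq3$, and $r$ denotes a positive integer. A finite non-empty set $A$ of sites of one sign is \df{$r$-tight} if $A+B(\Oo,r)$ contains at most $|A|+1$ sites of the other sign. A site $x$ is \df{$r$-lonely} if $\{x\}$ is $r$-tight.

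Let $g$ be the Green function of $\Z^d$, normalized so that
\[\sum_{i=1}^d\big(2g(x)-g(x+e_i)-g(x-e_i)\big)=\mathbf 1_{[x=\Oo]}.\]
It satisfies $|g(x)-g(x+e_i)|\leq C(1+\|x\|)^{1-d}$; see \cite[Section 4.3]{LL}. This bound is square-summable, so we may define
\[F_i(x):=\sum_y\big(g(x-y)-g(x+e_i-y)\big)\xi(y),\qquad F(x):=\sum_{i=1}^d|F_i(x)|,\]
and $\E F(x)\leq C$. Write $F(A):=\sum_{x\in A}F(x)$. Since $\sum_i(F_i(x)-F_i(x-e_i))=\xi(x)$, almost surely every finitely supported $\varphi$ satisfies
\begin{equation}\label{parts}
\sum_x\xi(x)\varphi(x)=\sum_x\sum_{i=1}^dF_i(x)\big(\varphi(x)-\varphi(x+e_i)\big).
\end{equation}

Fix $\e:=50^{-d}/200$. A site $y$ is \df{$r$-irregular} if $F(B(y,2r))>\e r^{d+1}$, or if one of the two signs occupies less than a third of $B(y,r/50)$. Given positive integers $M$ and $K$, we say that there is an \df{$r$-defect at $z$} if at least one of the following holds.
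\begin{enumerate}[(D1)]
\item $B(z,100Kr)$ contains two $r$-lonely sites, or an $r$-tight set with at least two elements.
\item $B(z,100Kr)$ contains $M$ sites that are $r$-irregular and whose pairwise distances exceed $r/3$.
\item $F(B(z,2r))>Mr^{d+1}$.
\end{enumerate}

\begin{proposition}[Defect bounds]\label{defects}
There exists $M=M(d)$ such that for every $K$ and all $r\geq1$, the probability of an $r$-defect at $z$ is at most $m^Cq_r$, for some $C=C(d,K)$.
\end{proposition}

It suffices to prove this for large $r$, which we do in the next two lemmas.

\subsection{Estimates}
\begin{lemma}[Tight sets]\label{tight}
For all large $r$, the probability of {\rm(D1)} is at most $m^Cq_r$, for some $C=C(d,K)$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $K$. Two distinct balls of radius $r$ cover at least $m^d+m^{d-1}$ sites. If both centres are $r$-lonely, there are at most $m^C$ possible configurations on the union. So two lonely sites occur in $B(z,100Kr)$ with probability at most $m^Cq_r$.

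For larger sets we apply the Brunn--Minkowski inequality to $A+[0,1]^d$ and $[-s,s]^d$. For every finite non-empty $A\subset\Z^d$ and every integer $s\geq0$, it gives
\begin{equation}\label{BM}
|A+B(\Oo,s)|\geq\big(|A|^{1/d}+2s\big)^d.
\end{equation}

First consider tight sets of size $k$, where $2\leq k\leq r^{d-1}$. There are at most $m^{Ck}$ choices for $A$, its sign, and the sites of the other sign in $A+B(\Oo,r)$. Each choice has probability $2^{-|A+B(\Oo,r)|}\leq q_r$. Thus the sizes $k<4^d$ contribute at most $m^Cq_r$. For $k\geq4^d$, \eqref{BM} gives
\[|A+B(\Oo,r)|\geq m^d+m^{d-1}+\tfrac12k^{1/d}m^{d-1}.\]
Moreover $k\log m=o(k^{1/d}m^{d-1})$, uniformly in $k\leq r^{d-1}$. So for large $r$ each such size contributes at most $q_r$.

Now let $A$ be a tight set with $|A|>r^{d-1}$; by symmetry, suppose that it consists of heads. Put $l:=\lceil\sqrt r\rceil$, tile $\Z^d$ by cubes of side $l$, and let $A'$ be the union of the cubes that meet $A$. There are at most $\exp(Cr^{d/2})$ possibilities for $A'$. Let $A'':=(A'+B(\Oo,r-l))\setminus A'$. Since $A'\cup A''\subset A+B(\Oo,r)$, tightness implies
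\begin{equation}\label{coarse}
\sum_{x\in A'}\xi(x)-|\TT\cap A''|\geq-1.
\end{equation}
Fix $A'$, put $L:=2(r-l)$, and define $a$ by $|A'|=a^dL^d$. Then $a\geq\frac12r^{-1/3}$, and by \eqref{BM},
\[|A''|\geq L^d\big((1+a)^d-a^d\big)\geq L^d(1+a)^{d-2}(1+2a).\]
We use the exponential Markov inequality with parameter $1/a$. Note that $\cosh(1/a)\leq\exp(1/(2a^2))$ and
\[\frac2{1+e^{-1/a}}=1+\tanh\frac1{2a}\geq1+\frac1{1+2a}\geq2^{1/(1+2a)}.\]
Hence \eqref{coarse} has probability at most
\[\exp\Big(\frac1a+L^d\Big(\frac{a^{d-2}}2-(1+a)^{d-2}\log2\Big)\Big)\leq2^{-L^d}\exp\Big(\frac1a-\frac{aL^d}6\Big).\]
Here we used $\log2-\frac12>\frac16$ and $(1+a)^{d-2}-1\geq\max(a,a^{d-2})$, which holds because $d\geq3$. Finally, $aL^d\geq cr^{d-1/3}$, whereas $m^d+m^{d-1}-L^d\leq Cr^{d-1/2}$. So the sum over all $A'$ is at most $q_r$ for large $r$.
\end{proof}

\begin{lemma}[Irregular sites]\label{irregular}
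There exists $M=M(d)$ such that for every $K$ and all sufficiently large $r$, each of {\rm(D2)} and {\rm(D3)} has probability at most $q_r$.
\end{lemma}

\begin{proof}
Fix sites $y_1,\dots,y_k$ whose pairwise distances exceed $r/3$, and put $L:=k^{1/d}r$. Write
\[X:=\sum_{j=1}^kF(B(y_j,2r))=\sum_xv(x)F(x),\]
where the multiplicity $v$ satisfies $v\leq C$ and $\|v\|_1\leq CL^d$. Then $\E X\leq CL^d$. Changing the coin at $y$ changes $X$ by at most $C\sum_xv(x)(1+\|x-y\|)^{1-d}$. Split the kernel at distance $L$. By Young's inequality, the $l^2$ norm of these bounds, as a function of $y$, is at most
\[CL\|v\|_2+CL^{1-d/2}\|v\|_1\leq CL^{1+d/2}.\]
The bounded differences inequality \cite{McD}, applied to truncations of the series for $F_i$ and followed by a passage to the limit, gives
\begin{equation}\label{conc}
\P(X>Ckr^d+t)\leq\exp\Big(-\frac{ct^2}{k^{1+2/d}r^{d+2}}\Big),\qquad t>0.
\end{equation}
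With $k=1$, this bounds the probability of (D3) by $\exp(-cM^2r^d)$ for large $r$.

If (D2) holds, then $k=\lceil M/2\rceil$ of its sites are irregular for the same reason. For given sites, the first reason has probability at most $\exp(-c\e^2k^{1-2/d}r^d)$ for large $r$, by \eqref{conc}. The second has probability at most $\exp(-ckr^d)$, by Hoeffding's inequality and the disjointness of the balls $B(y_j,r/50)$. The number of choices of the sites is polynomial in $r$, and $K$ enters only through this number. Since $q_r\geq\exp(-Cr^d)$ and $1-2/d>0$, a sufficiently large $M=M(d)$ works.
\end{proof}

\begin{proof}[Proof of Proposition \ref{defects}]
Combine Lemmas \ref{tight} and \ref{irregular}, and enlarge $C$ to cover small $r$.
\end{proof}

\section{Proof of Theorem \ref{space}}\label{secspace}
\subsection{Radii, Windows and Shells}
Take $M$ from Proposition \ref{defects}, and fix an integer
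\begin{equation}\label{choiceK}
K\geq M+9\cdot4^dM^2/\e.
\end{equation}
Put $\eta:=1/(1000K)$. Let $r_0=r_0(d)\geq100$ be a sufficiently large integer. Let $\rho(z)$ be the least integer $\rho\geq r_0$ such that there is no $r$-defect at $z$ for any $r\geq\rho$. Define the \df{radius} at $x$ by
\[\lambda(x):=\max_z\big(\rho(z)-\eta\|x-z\|\big).\]
By Proposition \ref{defects} and the Borel--Cantelli lemma, almost surely $\rho$ is finite and $\rho(z)=o(\|z\|)$, so the maximum exists. The function $\lambda$ is equivariant and $\eta$-Lipschitz, and $\lambda\geq\rho$. Thus
\begin{equation}\label{nodefect}
\text{for every $x$, there is no $\lfloor\lambda(x)\rfloor$-defect at $x$,}
\end{equation}
and
\begin{equation}\label{slow}
0.9\leq\lambda(x)/\lambda(z)\leq1.1\quad\text{for }x\in B(z,100K\lambda(z)).
\end{equation}

The \df{window} of $z$ is $W(z):=B(z,20K\lambda(z))$. The \df{shells} of $z$ are the $K$ sets
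\[B\big(z,(10j+6)\lambda(z)\big)\setminus B\big(z,10j\lambda(z)\big),\qquad1\leq j\leq K.\]
Each shell is connected in the nearest-neighbour lattice, and distinct shells are more than $4\lambda(z)$ apart. Sites $x,y$ are \df{close} if $\|x-y\|\leq\max(\lambda(x),\lambda(y))$. The Lipschitz property gives
\begin{equation}\label{reach}
\|x-y\|\leq\max(\lambda(x),\lambda(y))+1\quad\Longrightarrow\quad\|x-y\|\leq1.1\lambda(x).
\end{equation}
In particular, a site close to some $x\in W(z)$ is at distance less than $2\lambda(z)$ from $x$.

A site $x$ is \df{exceptional} if it is $\lfloor\lambda(x)\rfloor$-lonely. In that case $x$ and the nearest site of the other sign, with ties broken lexicographically, form a \df{reserved pair}. The pair has length at most $\lfloor\lambda(x)\rfloor+1$. Otherwise $x$ and $x+e_1$ would both be $\lfloor\lambda(x)\rfloor$-lonely, contrary to \eqref{nodefect}. Let $V$ be the set of sites in no reserved pair. Let $G$ be the graph on $V$ that joins close sites of opposite signs. It is locally finite by \eqref{reach}.

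\begin{lemma}[Local Hall condition]\label{local}
For every $z$, there is at most one exceptional site whose reserved pair meets $W(z)$. In particular, the reserved pairs are disjoint. Every non-empty set $A\subset V\cap B(z,18K\lambda(z))$ of one sign has at least $|A|+1$ neighbours in $G$.
\end{lemma}

\begin{proof}
Let $z'$ minimize $\lambda$ on $B:=B(z,22K\lambda(z))$, and put $r:=\lfloor\lambda(z')\rfloor$. By \eqref{slow}, $B\subset B(z',100Kr)$. So by \eqref{nodefect}, $B$ contains at most one $r$-lonely site, and no $r$-tight set with two or more elements. If a reserved pair meets $W(z)$, then its exceptional site lies in $B$ by \eqref{reach}, and is therefore $r$-lonely. This proves the first claim.

At least $|A|+2$ sites of the other sign are close to sites of $A$. For $|A|\geq2$ this is because $A$ is not $r$-tight, and for $|A|=1$ it is because $V$ contains no exceptional site. These sites lie in $W(z)$, so at most one of them is outside $V$.
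\end{proof}

Call $y$ \df{bad} if it is $r$-irregular for every integer $r\in[\lambda(y)/2,2\lambda(y)]$, and \df{good} otherwise. By \eqref{slow}, a bad site in $B(z,40K\lambda(z))$ is $\lfloor\lambda(z)\rfloor$-irregular. Hence \eqref{nodefect} gives, for every $z$:
\begin{equation}\label{few}
\begin{gathered}
B(z,40K\lambda(z))\text{ does not contain $M$ bad sites}\\
\text{whose pairwise distances exceed }\lambda(z)/3.
\end{gathered}
\end{equation}

\begin{lemma}[One end]\label{oneend}
Almost surely $G$ is connected and one-ended.
\end{lemma}

\begin{proof}
Fix a site $z$. By \eqref{few}, the bad sites of $W(z)$ are covered by fewer than $M$ balls of radius $\lambda(z)/3$. Each ball meets at most one shell of $z$, so some shell $\Sigma$ consists of good sites. If $x$ is good, then $B(x,\lambda(x)/25)$ contains vertices of both signs, since $r_0$ is large. For lattice neighbours $x,x'\in\Sigma$, the vertices in the two corresponding balls span a complete bipartite graph. Hence all vertices in $\Sigma$ are connected within $W(z)$.

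No component of $G$ lies in the ball enclosed by $\Sigma$: by Lemma \ref{local} it would have both more heads than tails and more tails than heads. No edge jumps over $\Sigma$. It follows that all vertices in $B(z,10\lambda(z))$ are connected within $W(z)$.

Every ball $B(z,1)$ meets $V$. Moving $z$ along lattice paths, we see that $G$ is connected. Since $20K\lambda(z)\leq20K\lambda(\Oo)+\|z\|/50$, a finite set meets only finitely many windows. So after its deletion all vertices outside a large box remain connected.
\end{proof}

\subsection{Hall's Condition}
Theorem \ref{bks} requires a fractional matching that is positive on every edge, so we set aside a little mass in advance. Give each edge $\{x,y\}$ of $G$ the weight $w(x,y):=c(\lambda(x)+\lambda(y))^{-2d}$. By \eqref{slow} and \eqref{reach}, we can choose $c>0$ so that the edges meeting any given window have total weight at most $1$. Give reserved pairs the weight $1$, and all other pairs the weight $0$. Then the pairs meeting a window have total weight at most $2$. Let
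\[b(x):=1-\sum_yw(x,y)\in[0,1],\qquad b(A):=\sum_{x\in A}b(x).\]
Thus $b$ vanishes outside $V$. For a set $U$ of sites, let $U^+\supset U$ be the set of sites close to some site of $U$. Lemma \ref{local}, applied to $A\cap V$, shows that
\begin{equation}\label{localb}
b(\TT\cap A^+)\geq b(A)\quad\text{for }A\subset\HH\cap B(z,18K\lambda(z)),
\end{equation}
because the extra neighbour compensates for the weights. The same holds with $\HH$ and $\TT$ exchanged.

\begin{proposition}[Global Hall condition]\label{hall}
Almost surely, every finite $U\subset\Z^d$ satisfies
\[D(U):=b(\TT\cap U^+)-b(\HH\cap U)\geq0.\]
\end{proposition}

To a finite set $U$ we associate the function
\[u(x):=\min\big(1,\operatorname{dist}(x,U)/\lambda(x)\big)\]
and the \df{interface} $\Gamma(U):=\{x:\frac14\leq u(x)\leq\frac34\}$. We have $\{u=0\}=U$ and $\{u<1\}\subset U^+$, so the interface is finite. Since $\lambda u$ and $\lambda$ are both $1$-Lipschitz,
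\begin{equation}\label{ulip}
|u(x)-u(x')|\leq2\|x-x'\|/\lambda(x).
\end{equation}
We first use \eqref{localb} to remove small isolated pieces of the interface.

\begin{lemma}[Islands and cavities]\label{surgery}
If $z\in\Gamma(U)$ and some shell of $z$ misses $\Gamma(U)$, then there is a finite set $U'$ with $D(U')\leq D(U)$ and $|\Gamma(U')|<|\Gamma(U)|$.
\end{lemma}

\begin{proof}
Let $B_1\subset B_2\subset B_3$ be the balls about $z$ of radii $10j\lambda(z)$, $(10j+3)\lambda(z)$ and $(10j+6)\lambda(z)$, where $B_3\setminus B_1$ is the shell in question. Note that $B_1^+\subset B_2$ and $B_2^+\subset B_3$. The shell is connected, so by \eqref{ulip} either $u>\frac34$ throughout it, or $u<\frac14$ throughout it.

In the first case $U$ misses the shell, and we take $U':=U\setminus B_1$. Then $(U')^+$ misses $B_2$, while $(U\cap B_1)^+\subset B_2$. So $D(U)=D(U')+D(U\cap B_1)$, and the last term is non-negative by \eqref{localb}.

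In the second case the shell lies in $U^+$, and we take $U':=U\cup B_2$. The set $A$ of tails in $(U')^+\setminus U^+$ lies in $B_1$, and $A^+\subset B_2\setminus U$. So by \eqref{localb} for tails,
\[D(U)-D(U')=b\big(\HH\cap(B_2\setminus U)\big)-b(A)\geq0.\]

In both cases $U$ changes only in $B_2$, so $u$ changes only in $B_3$. Throughout $B_3$, the new function is above $\frac34$ in the first case and below $\frac14$ in the second. Thus $\Gamma(U')=\Gamma(U)\setminus B_3$, which omits $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hall}]
By Lemma \ref{surgery}, we may assume that every shell of every site of $\Gamma:=\Gamma(U)$ meets $\Gamma$. Let $\varphi:=\min(1,\max(0,2-3u))$. Since $\varphi=1$ on $U$ and $\varphi=0$ outside $U^+$,
\begin{equation}\label{identity}
D(U)=\sum_{\TT\cap U^+}b\,(1-\varphi)+\sum_{\HH\setminus U}b\,\varphi-\sum_{\Z^d}b\,\xi\,\varphi.
\end{equation}
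Choose a maximal set $Y\subset\Gamma$ such that $\|y-y'\|>(\lambda(y)+\lambda(y'))/4$ for distinct $y,y'\in Y$. The balls $B(y,\lambda(y))$, $y\in Y$, cover $\Gamma$, and the balls $B_y:=B(y,\lambda(y)/25)$ are disjoint.

By \eqref{ulip}, on $B_y$ we have $0<u<1$ and $|\varphi-\varphi(y)|<\frac14$. So $B_y\subset U^+\setminus U$, and one of $\varphi$ and $1-\varphi$ is at least $\frac14$ throughout $B_y$. Hence $B_y$ contributes at least $\frac14\min(b(\HH\cap B_y),b(\TT\cap B_y))$ to the first two sums in \eqref{identity}, all of whose terms are non-negative.

The last sum in \eqref{identity} equals
\[\sum_x\xi(x)\varphi(x)-\sum_{h\in\HH,\,t\in\TT}w(h,t)\big(\varphi(h)-\varphi(t)\big).\]
For lattice neighbours $x,x'$ we have $|\varphi(x)-\varphi(x')|\leq6/\lambda(x)$, and the difference vanishes unless $x\in\Gamma$. So by \eqref{parts} and \eqref{slow}, the first term is at most $\sum_{y\in Y}7F(B(y,\lambda(y)))/\lambda(y)$. If $w(h,t)>0$ and $\varphi(h)\neq\varphi(t)$, then a shortest lattice path from $h$ to $t$ meets $\Gamma$, and by \eqref{reach} we have $h\in W(y)$ for some $y\in Y$. So the second term is at most $2|Y|$ in absolute value. Altogether $D(U)\geq\sum_{y\in Y}\delta(y)$, where
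\[\delta(y):=\frac14\min\big(b(\HH\cap B_y),b(\TT\cap B_y)\big)-\frac{7F(B(y,\lambda(y)))}{\lambda(y)}-2.\]

If $y$ is good, choose $r\in[\lambda(y)/2,2\lambda(y)]$ such that $y$ is not $r$-irregular. Then $B(y,r/50)\subset B_y$ and $B(y,\lambda(y))\subset B(y,2r)$. By the choice of $\e$, and since $r_0$ is large,
\begin{equation}\label{gain}
\delta(y)\geq\frac14\Big(\frac13\Big(\frac r{50}\Big)^d-2\Big)-14\e r^d-2\geq\e r^d\geq\e2^{-d}\lambda(y)^d.
\end{equation}
For any $y$, \eqref{nodefect} rules out (D3) at $y$ with $r=\lfloor\lambda(y)\rfloor$, and so
\begin{equation}\label{loss}
\delta(y)\geq-9M\lambda(y)^d.
\end{equation}

It remains to show that the good points of $Y$ outweigh the bad ones. By \eqref{slow} and \eqref{few}, every ball $B(z,40K\lambda(z))$ contains fewer than $M$ bad points of $Y$. Let $y\in Y$ be bad. Each of its $K$ shells contains a site of $\Gamma$, and this site is close to a point of $Y$. The $K$ points so obtained are distinct and lie in $W(y)$, and at least $K-M$ of them are good. Assign these good points to $y$. If $y'$ is assigned to $y$, then $\lambda(y)\leq2\lambda(y')$ and $y\in B(y',40K\lambda(y'))$. So each good point is assigned fewer than $M$ times, and
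\[(K-M)\sum_{y\in Y\text{ bad}}\lambda(y)^d\leq2^dM\sum_{y\in Y\text{ good}}\lambda(y)^d.\]
Together with \eqref{gain}, \eqref{loss} and \eqref{choiceK}, this gives $\sum_{y\in Y}\delta(y)\geq0$.
\end{proof}

\subsection{The Matching and Its Tail}
\begin{lemma}\label{matchG}
The graph $G$ has an equivariant perfect matching.
\end{lemma}

\begin{proof}
Call a non-negative function on the edges of $G$ \df{admissible} if its sum at each head $h$ equals $b(h)$ and its sum at each tail $t$ is at most $b(t)$. By Proposition \ref{hall} and the max-flow min-cut theorem, the demands of any finite set of heads can be met. By local finiteness and compactness, the admissible functions form a non-empty compact convex set. This set depends measurably on $\gamma$, so we may select an admissible $f(\gamma;\cdot,\cdot)$ measurably. Extend it by zero to all pairs of sites.

The averages
\[\frac1{|B(\Oo,n)|}\sum_{z\in B(\Oo,n)}f(\theta^z\gamma;x+z,y+z)\]
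are admissible. Along a subsequence they converge weakly in $L^2(\P)$ for all $x,y$, and the limit $f^*$ is equivariant. It is also admissible, because on the event $\{\lambda(x)\leq l\}$ the constraint at $x$ involves a fixed finite set of pairs. Mass transport applied to $w$ gives $\E(b(\Oo);\Oo\in\HH)=\E(b(\Oo);\Oo\in\TT)$. Applied to $f^*$, it then shows that the sum of $f^*$ at each tail $t$ equals $b(t)$ almost surely. So $f^*+w$ is a fractional perfect matching of $G$ that is positive on every edge. Now apply Lemma \ref{oneend} and Theorem \ref{bks}.
\end{proof}

\begin{proof}[Proof of \eqref{spaceupper}]
Let $\Phi$ consist of the reserved pairs and the matching of Lemma \ref{matchG}. It suffices to treat $r\geq r_0$. If a reserved pair is longer than $r$, then all coins within distance $r$ of its exceptional site agree. By mass transport, $\Oo$ belongs to such a pair with probability at most $2\cdot2^{1-m^d}$.

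Suppose instead that $\Oo$ is close to a site $y$ with $\|y\|>r$. Then $\lambda(x)\geq\|y\|$ for $x=\Oo$ or $x=y$. So for some $z$,
\[\rho(z)\geq\|y\|+\eta\|x-z\|\geq\max(r+1,\eta\|z\|).\]
With $s:=\rho(z)-1\geq r$, there is an $s$-defect at $z$, and $\|z\|\leq(s+1)/\eta$. By Proposition \ref{defects}, the probability that such $s$ and $z$ exist is at most
\[\sum_{s\geq r}\big|B(\Oo,(s+1)/\eta)\big|\,(2s+1)^Cq_s\leq m^{C'}q_r,\]
for some $C'=C'(d)$.
\end{proof}

\begin{proof}[Proof of \eqref{spacelower}]
Given a rule, let $S$ be the set of $r$-lonely sites $x$ with $\|\Phi(x)-x\|>r$. If $\gamma$ is constant on $B(\Oo,r)$, then $\Oo\in S$. With probability $q_r$, the only tail in $B(\Oo,r)\cup B(e_1,r)$ is $e_2$. On this event $\gamma$ is constant on neither ball, and at least one of $\Oo$ and $e_1$ lies in $S$. By translation invariance,
\[\P(\Oo\in S)\geq2^{1-m^d}+\tfrac12q_r.\]
Mass transport gives $\P(\Phi(\Oo)\in S)=\P(\Oo\in S)$, and each of these two events implies $Z>r$. If both occur, then $B(\Oo,r)$ and $B(\Phi(\Oo),r)$ share at most $4<2^d$ sites, which forces $Z\geq2r$. Hence $\P(Z>r)\geq2\P(\Oo\in S)-\P(Z\geq2r)$.
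\end{proof}

\section*{Open Problems}
\begin{enumerate}
\item For $d=2$, what is the infimum over all rules of $\limsup_{r\to\infty}r\sqrt{\log r}\,\P(Z>r)$? Theorem \ref{plane} shows that it is positive and finite, but we have not determined it. The constant in the Ajtai--Koml\'os--Tusn\'ady theorem on the torus was recently identified in \cite{AGGT}, and those methods may be relevant.

\item Our rules rely on compactness arguments. Can the tails in Theorems \ref{plane} and \ref{space} be attained by a rule in which the partner of the origin is almost surely determined by the coins in a finite random box?

\item Soo \cite{Soo} also asks about oriented rules, in which every head is coordinatewise at least as large as its partner. Our constructions are not oriented. For $d\geq3$, is there an oriented rule with tail $(4+o(1))2^{-(r+1)^d}$?
\end{enumerate}

\end{document}
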